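\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\operatorname{Re}}
\newcommand{\I}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cR}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fp}{\mathfrak{p}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Resolution into contracting spheres for 3D NLS]
{On the resolution of radial blow-up solutions to the 3D cubic nonlinear Schr\"odinger equation into contracting spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the 3d focusing cubic nonlinear Schr\"odinger equation, the gradient of a radial $H^1$ solution that blows up at time $T$ grows, on average, no faster than $(T-t)^{-2/3}$. We classify all radial blow-up solutions at this order, with no assumption on their size or shape. Each one is a superposition of a possibly empty family of explicit contracting spheres and a remainder whose gradient is $o((T-t)^{-2/3})$ in the time-averaged sense. The masses $m_j$ of the spheres converge, their radii are asymptotic to a universal constant times $m_j^{1/3}(T-t)^{1/3}$, and their profile is the one-dimensional soliton. In particular, the averaged blow-up rate always has a limit, which we compute. The proof combines a monotonicity formula in contracting coordinates with a higher-order virial identity that comes from the integrability of the one-dimensional cubic equation.
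\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

We study the focusing cubic nonlinear Schr\"odinger (NLS) equation in three space dimensions,
\begin{equation}
\label{E:NLS}
i\partial_t u+\Delta u+|u|^2u=0,\qquad (x,t)\in\cR^3\times\cR .
\end{equation}
Data in $H^1$ give rise to a unique maximal solution, which conserves
$$
M[u]=\int|u|^2\,dx,\qquad E[u]=\frac12\int|\nabla u|^2\,dx-\frac14\int|u|^4\,dx .
$$
If its lifespan $T$ is finite, then $\|\nabla u(t)\|_{L^2}\geq c(T-t)^{-1/4}$; see \cite{Caz}. Sharp conditions for blow-up below the ground state threshold were given by Holmer-Roudenko \cite{HR} for radial or finite variance data, and recently by Yang \cite{Y} for all $H^1$ data. Our subject is what a radial solution looks like as $t\to T$.

One known mechanism is self-similar blow-up, at the rate $(T-t)^{-1/4}$. Its profile was constructed by Donninger-Sch\"orkhuber \cite{DS} and Dahne-Figueras \cite{DF}, and the corresponding $H^1$ solutions by Li \cite{Li}. Another is the collapse of a thin spherical shell, considered in the physics literature in \cite{DZR} and observed numerically by Fibich-Gavish-Wang \cite{FGW}. Holmer-Roudenko \cite{HR} derived heuristically its profile, its radius $\sim(T-t)^{1/3}$ and its thickness $\sim(T-t)^{2/3}$, with all constants. They also raised the possibility of several such spheres, with or without a further singularity at the origin. Solutions with one sphere were then built by Merle-Rapha\"el-Szeftel \cite{MRS} and Holmer-Perelman-Roudenko \cite{HPR}. Moreover, no radial solution is faster. By \cite[Theorem 1.1]{MRS}, every radial $H^1$ solution to \eqref{E:NLS} that blows up at time $T<\infty$ satisfies
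\begin{equation}
\label{E:MRS}
\int_t^T(T-s)\|\nabla u(s)\|_{L^2}^2\,ds\leq C(u_0)\,(T-t)^{2/3}.
\end{equation}

This leaves two basic questions:
\begin{enumerate}
\item[1.] Is the contracting sphere a special construction, or must every solution that saturates \eqref{E:MRS} be made of such spheres?
\item[2.] Does a blow-up solution settle down at this order, or can its rate and its distribution of mass oscillate as $t\to T$?
\end{enumerate}
To our knowledge, the earlier results that apply to arbitrary radial blow-up solutions of \eqref{E:NLS} are bounds on norms and concentration estimates \cite{HR,MR,MRS}, and none of them identifies a profile. We answer both questions.

For $m>0$, put
\begin{equation}
\label{E:param}
c(m)=\frac{3^{1/6}}{2\pi^{1/3}}\,m^{1/3},\qquad \lambda_m(t)=\frac{2\sqrt3}{c(m)}\,(T-t)^{2/3},
\end{equation}
and define the sphere with radius $r_0$ and phase $\vartheta$ by
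$$
S_m(t;r_0,\vartheta)(x)=\frac{e^{i\vartheta}}{\lambda_m(t)}\,\mathcal P\Big(\frac{|x|-r_0}{\lambda_m(t)}\Big),\qquad \mathcal P(z)=\sqrt2\,e^{-iz/\sqrt3}\sech z .
$$
If $r_0=c(m)(T-t)^{1/3}$, its mass tends to $m$. Let $m_*\in[0,M[u]]$ be the mass that the weak-$*$ limit of $|u(t)|^2dx$, as $t\to T$, gives to the origin.\footnote{This limit exists by \eqref{E:MRS}; see the proof of Proposition \ref{P:limit}.}

\begin{theorem}
\label{T:main}
Let $u$ be a radial $H^1$ solution to \eqref{E:NLS} that blows up at time $T<\infty$. Then there exist $J\in\{0,1,2,\dots,\infty\}$, a nonincreasing family $m_1\geq m_2\geq\dots$ of $J$ positive numbers, and $m_0\geq0$, with $m_0+\sum_{j\geq1}m_j=m_*$, such that the following holds as $t\to T$. We write $c_j=c(m_j)$.

{\rm 1.} For every $\varphi\in C_c([0,\infty))$,
$$
\int\varphi\Big(\frac{|x|}{(T-t)^{1/3}}\Big)|u(x,t)|^2\,dx\ \longrightarrow\ m_0\varphi(0)+\sum_{j\geq1}m_j\varphi(c_j).
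$$

{\rm 2.} There are an integer-valued function $J(t)\leq J$ tending to $J$, and measurable functions $r_j(t)$, $\vartheta_j(t)$ with
$$
\frac{r_j(t)}{(T-t)^{1/3}}\to c_j,\qquad \frac{|r_j(t)-r_l(t)|}{(T-t)^{2/3}}\to\infty\quad(j\neq l),
$$
such that
\begin{equation}
\label{E:resolution}
\begin{gathered}
u(t)=\sum_{j=1}^{J(t)}S_{m_j}\big(t;r_j(t),\vartheta_j(t)\big)+\tilde u(t),\\
\frac1{T-t}\int_t^T(T-s)^{4/3}\|\nabla\tilde u(s)\|_{L^2}^2\,ds\to0 .
\end{gathered}
\end{equation}

{\rm 3.} If $J\geq1$, then $\liminf\,(T-t)^{2/3}\|\nabla u(t)\|_{L^2}>0$. If $m_j$ occurs only once in the family, then for all small $\delta>0$,
$$
\inf_{r_0,\vartheta}\|u(t)-S_{m_j}(t;r_0,\vartheta)\|_{L^2(\{\,|\,|x|(T-t)^{-1/3}-c_j|\leq\delta\})}\to0 .
$$
\end{theorem}

This is a soliton resolution at the scale of the contracting spheres. The profile and the constant $c(m)$ are the ones predicted in \cite{HR}. The theorem also turns \eqref{E:MRS} into an asymptotic formula.

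\begin{corollary}
\label{C:rate}
For every radial $H^1$ solution that blows up at time $T<\infty$,
$$
\lim_{t\to T}\frac1{(T-t)^{2/3}}\int_t^T(T-s)\|\nabla u(s)\|_{L^2}^2\,ds=\frac{3^{1/3}}{48\pi^{2/3}}\sum_{j\geq1}m_j^{5/3}.
$$
This is at most $\frac{3^{1/3}}{48\pi^{2/3}}M[u]^{5/3}$, with equality exactly when $J=1$ and $m_1=M[u]$.
\end{corollary}

Equality holds for the solutions of \cite{MRS,HPR}. Note that the $\dot H^1$ statement \eqref{E:resolution}, like \eqref{E:MRS}, is averaged in time, whereas parts 1 and 3 involve no averaging. When $J=0$, the theorem says that the solution is strictly slower than $(T-t)^{-2/3}$ on average, and it does not describe the solution further.

The proof has two main steps. In coordinates that contract at the rate $(T-t)^{1/3}$, the virial identity and the energy combine into a functional whose derivative is minus the total ``pressure''. This is in the spirit of Giga-Kohn \cite{GK}, and the exterior region is treated as in Ogawa-Tsutsumi \cite{OT}. The pressure has no sign at a fixed time, but we show that its time averages are nonnegative up to a power of $T-t$. For this we borrow from Yang \cite{Y} the idea of building a virial multiplier from the slope-constrained projection of the cumulative mass. It follows that the mass sits on discrete spheres that move self-similarly.

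Near one sphere, the solution is a small perturbation of a solution to the one-dimensional cubic NLS. The usual conservation laws do not distinguish separate solitons from a multi-soliton bound state that breathes forever. The second step excludes such states. We use the generating function of the conservation laws of Zakharov-Shabat \cite{ZS}, in a low-regularity form related to \cite{KVZ,KT,HKV}. With a weight that behaves like $r^{8/3}$, the drift of a suitable combination is, up to small errors, a sum of squares that vanishes only on solitons. For standing waves, this weight is familiar from generalized Pohozaev identities (see \cite{SW}). Finally, an almost monotonicity property of the mass, of the kind used in \cite{MMT}, gives the convergence of the parameters.

The paper is arranged as follows. In \S\ref{S:virial} we prove the monotonicity formula, and in \S\ref{S:conc} we deduce the concentration on spheres. The one-dimensional identities are derived in \S\ref{S:1d} and applied in \S\ref{S:profile} to find the profile. Theorem \ref{T:main} and Corollary \ref{C:rate} are proved in \S\ref{S:conv}. We close in \S\ref{S:general} with some questions that remain open.

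\section{The virial identity in contracting coordinates}
\label{S:virial}

From now on $u$ is as in Theorem \ref{T:main}. Constants may depend on $u$ and on fixed test functions. All differential identities are derived for smooth solutions and extend to $H^1$ solutions, in integrated form, by the usual approximation.

Let $r=|x|$ and
$$
\tau=T-t,\qquad \sigma=-\log\tau,\qquad \ep=\tau^{1/3}=e^{-\sigma/3},\qquad y=r/\ep,
$$
and set $\psi(\sigma,y)=\ep^{1/2}e^{iy^2/12\ep}\,r\,u(r,t)$. Then $\psi(\sigma,0)=0$ and
\begin{equation}
\label{E:psi}
i\ep\psi_\sigma+\ep^2\psi_{yy}+\frac{y^2}{18}\psi+\frac{\ep}{y^2}|\psi|^2\psi=0 .
\end{equation}
We introduce the densities
$$
\rho=|\psi|^2,\qquad p=\ep\I\bar\psi\psi_y,\qquad k=\ep^2|\psi_y|^2,\qquad w=\frac{\ep|\psi|^4}{y^2},
$$
and the \emph{pressure} $\Pi=2k-\frac12w$. For real $\xi$, constant or depending on $y$, we write
$$
k^\xi=|\ep\psi_y-i\xi\psi|^2=k-2\xi p+\xi^2\rho .
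$$
From \eqref{E:psi},
\begin{equation}
\label{E:local}
\rho_\sigma+2p_y=0,\qquad
p_\sigma+\Pi_y=\frac y9\rho-\frac wy-\frac p3+\frac{\ep^2}2\rho_{yyy}.
\end{equation}
The second law produces no boundary term when it is tested against a function that is a multiple of $y$ near $0$. Conservation of mass and energy give $\int\rho\,dy=M[u]/4\pi$ and
\begin{equation}
\label{E:energy}
\cK(\sigma):=\int k^{y/6}\,dy=\frac{\tau^{4/3}}{4\pi}\|\nabla u(t)\|_{L^2}^2=\frac12\int w\,dy+\frac{\ep^4E[u]}{2\pi}.
\end{equation}
The bound \eqref{E:MRS} becomes
\begin{equation}
\label{E:apriori}
\int_\sigma^{\sigma+1}\cK(\sigma')\,d\sigma'\leq C .
\end{equation}
On bounded intervals of $y$ we have $\int(k+w)\leq C(1+\cK)$ and $\int|p|\leq C(1+\cK)^{1/2}$. We will also use the elementary inequality
\begin{equation}
\label{E:GN}
\ep\|f\|_{L^\infty}^2\leq\|f\|_{L^2}\|\ep f_y-i\xi f\|_{L^2}\qquad\text{if }f(0)=0 .
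\end{equation}

Let $\mathcal B$ be the set of real $b\in C_c^\infty([0,\infty))$ that are constant near $0$. Given $\zeta\in C_c^\infty(\cR)$, write $\langle F\rangle(\sigma)=\int\zeta(\sigma'-\sigma)F(\sigma')\,d\sigma'$. The goal of this section is:

\begin{proposition}
\label{P:pressure}
For every $b\in\mathcal B$ and every $\zeta$, the function $\langle\int b\,\Pi\,dy\rangle$ is integrable near $\sigma=+\infty$ and tends to $0$.
\end{proposition}

It follows from an upper bound and a lower bound.

\begin{lemma}
\label{L:upper}
For every large $R$ there are $b_R\in\mathcal B$, with $b_R\geq0$ and $b_R=1$ on $[0,R]$, and a function $\mathcal L(\sigma)$, with $|\mathcal L|\leq C(1+\cK)^{1/2}$, such that
$$
\frac{d\mathcal L}{d\sigma}\leq-\int b_R\,\Pi\,dy+C\ep .
$$
\end{lemma}

\begin{proof}
Let $\theta$ be smooth and nondecreasing, with $\theta=0$ on $[0,R]$ and $\theta=1$ on $[2R,\infty)$. Put $\chi=1-\theta^2$, $X=y\chi$, $b_R=\chi-y\chi'$ and $\xi=\frac y6-y^{-3}$. Define $\Phi$ by $\Phi(0)=0$ and
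$$
2\Phi'-\tfrac13X+\tfrac43y=8\theta^2\xi .
$$
Then $\Phi'=-4y^{-3}$ for large $y$, so $\Phi$ is bounded. Let $\mathcal L=\int(Xp+\Phi\rho)\,dy$.

With $h=4k+\frac{y^2}9\rho-2w$ we have $X(\frac y9\rho-\frac wy)=\chi(h-2\Pi)$, while \eqref{E:energy} says that $\int(h-\frac43yp)=O(\ep^4)$. Hence \eqref{E:local} gives
$$
\frac{d\mathcal L}{d\sigma}=-\int b_R\Pi-\int\theta^2(h-8\xi p)+O(\ep^2).
$$
For $y\geq2$,
$$
h-8\xi p=4k^\xi+\Big(\frac{y^2}9-4\xi^2\Big)\rho-2w\geq4k^\xi+\frac\rho{y^2}-2w .
$$
Writing $\mathsf M=\int\rho$ and applying \eqref{E:GN} to $\theta\psi/y$, we obtain
$$
2\int\theta^2w\leq2\mathsf M\ep\|\theta\psi/y\|_{L^\infty}^2\leq\int\theta^2\frac\rho{y^2}+\frac{\mathsf M^2}{R^2}\int\theta^2k^\xi+C\ep .
$$
The lemma follows for $R\geq\max(2,\mathsf M)$.
\end{proof}

\begin{lemma}
\label{L:lower}
Let $\zeta\geq0$, let $b\in\mathcal B$ be nonnegative, and let $\xi\in\cR$. If $\xi\neq0$, assume that $b(0)=0$. Then
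$$
\Big\langle\int b\,\big(2k^\xi-\tfrac12w\big)\,dy\Big\rangle(\sigma_0)\geq-Ce^{-\sigma_0/72}.
$$
\end{lemma}

\begin{proof}
We work on the support of $\zeta(\cdot-\sigma_0)$, where $\ep\sim\ep_0=e^{-\sigma_0/3}$. Fix
$$
\ell=\ep_0^{1/24},\qquad L=\ep_0^{1/2},\qquad H=\ep_0^{-3/8}.
$$
By \eqref{E:apriori}, it is enough to bound the integral below by $\frac d{d\sigma}G-C\ell(1+\cK)$ for some $G$ with $|G|\leq C\ell(1+\cK)$.

\emph{Step 1. Near the origin.} Let $\theta_1\in\mathcal B$, $0\leq\theta_1\leq1$, be equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\theta_\ell=\theta_1(\cdot/\ell)$ and $X_\ell=\theta_1\int_0^y\theta_\ell$. Then $0\leq X_\ell\leq2\ell$, $X_\ell'=\theta_\ell+O(\ell)$ and $X_\ell'''=O(\ell^{-2})$. So \eqref{E:local} gives
\begin{equation}
\label{E:origin}
\int\theta_\ell\Pi=\frac d{d\sigma}\int X_\ell p+\int\frac{X_\ell}yw+O\big(\ell(1+\cK)+\ep^2\ell^{-2}\big).
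\end{equation}
The second term on the right is nonnegative. This takes care of the part $b(0)\theta_\ell$ of $b$. We may therefore replace $b$ by $b(1-\theta_\ell)$, and assume that $b$ vanishes for $y\leq\ell$ and satisfies $|\partial_y^ab|\leq C\ell^{-a}$ for $a\leq3$.

\emph{Step 2. The multiplier.} Let a bar denote convolution in $y$ with a standard nonnegative mollifier supported in $[-L,L]$, followed by evaluation at $y+2\xi(\sigma-\sigma_0)$. Put
$$
n=\overline{b\rho},\qquad \jmath=\overline{b(p-\xi\rho)},\qquad \Sigma=\overline{b(2k^\xi-\tfrac12w)}.
$$
These are smooth in $y$ and supported inside a fixed compact interval $I$. By \eqref{E:local},
$$
n_\sigma+2\jmath_y=F_1,\qquad \jmath_\sigma+\Sigma_y=F_2,
$$
where $F_1=2\overline{b'p}$ and
$$
\|F_1\|_{L^1}\leq C\ell^{-1}(1+\cK)^{1/2},\qquad \|F_2\|_{L^1}\leq C\ell^{-1}(1+\cK)+C\ep^2L^{-3}.
$$
Also $\|\jmath\|_{L^2}\leq CL^{-1/2}(1+\cK)^{1/2}$. The cumulative mass $\mathsf m=\int_{-\infty}^yn$ satisfies $\mathsf m_\sigma=-2\jmath+F_0$, with $\|F_0\|_{L^2(I)}\leq C\ell^{-1}(1+\cK)^{1/2}$.

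Let $\mathsf P$ be the nearest point projection of $L^2(I)$ onto the closed convex set of all $f$ such that $Hy-f$ is nondecreasing. Define $X=H^{-1}\mathsf P\mathsf m$. The function $Hy-\mathsf P\mathsf m$ is the derivative of the convex envelope of a primitive of $Hy-\mathsf m$ (see \cite[Chapter 1]{BBBB}). Thus it is Lipschitz, it equals $Hy-\mathsf m$ at interior contact points, and it is constant on each interval without contact. Also, $\mathsf P\mathsf m$ takes values between $\min\mathsf m$ and $\max\mathsf m$, since truncation preserves the convex set. Therefore
$$
0\leq X\leq C/H,\qquad 0\leq X_y\leq1,\qquad X_y=1\ \text{ a.e.\ on }\{n>H\}.
$$
A projection onto a closed convex set is monotone and $1$-Lipschitz. So $X$ is locally Lipschitz in $\sigma$ with values in $L^2(I)$, and for almost every $\sigma$ we have $(X_\sigma,\mathsf m_\sigma)_{L^2}\geq0$ and $\|X_\sigma\|_{L^2}\leq H^{-1}\|\mathsf m_\sigma\|_{L^2}$. It follows that
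$$
(X_\sigma,\jmath)_{L^2}\leq\tfrac12(X_\sigma,F_0)_{L^2}\leq CH^{-1}L^{-1/2}\ell^{-1}(1+\cK)\leq C\ell(1+\cK).
$$
Since $\frac d{d\sigma}\int X\jmath=(X_\sigma,\jmath)_{L^2}+\int X_y\Sigma+\int XF_2$, we get
\begin{equation}
\label{E:highdens}
\int X_y\Sigma\geq\frac d{d\sigma}\int X\jmath-C\ell(1+\cK),\qquad \Big|\int X\jmath\Big|\leq C\ell(1+\cK).
\end{equation}

\emph{Step 3. The low density region.} We have $\Sigma\geq-\frac12\overline{bw}$. Moreover $\overline{bw}\leq\ell^{-2}\ep\,n\sup\rho$, where the supremum is over an interval of length $2L$ that moves with $y$. This supremum is at most the mean of $\rho$ plus the integral of $|\rho_y|$ over the interval. Hence
\begin{align*}
\int(1-X_y)\Sigma\geq-\frac12\int_{\{n\leq H\}}\overline{bw}
&\geq-\ell^{-2}H\Big(\ep\int\rho+2L\int\ep|\rho_y|\Big)\\
&\geq-C\ell^{-2}HL(1+\cK).
\end{align*}
Now $\ell^{-2}HL=\ell$ and $\int\Sigma=\int b(2k^\xi-\frac12w)$. Adding \eqref{E:highdens} finishes the proof.
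\end{proof}

\begin{proof}[Proof of Proposition \ref{P:pressure}]
We may assume $\zeta\geq0$. By \eqref{E:apriori}, $\langle\mathcal L\rangle$ is bounded. So Lemma \ref{L:upper} bounds the integrals of $\langle\int b_R\Pi\rangle$ from above, uniformly in the interval of integration. By Lemma \ref{L:lower} its negative part is integrable, and hence so is $\langle\int b_R\Pi\rangle$. For $b$ supported in $[0,R]$, apply Lemma \ref{L:lower} to $\|b\|_{L^\infty}b_R\pm b$ to get the integrability of $\langle\int b\Pi\rangle$. This function has a bounded derivative, so it tends to $0$.
\end{proof}

\section{Concentration of the mass on spheres}
\label{S:conc}

We now describe the limits of the densities along sequences of times.

\begin{proposition}
\label{P:limit}
Every sequence $\sigma_i\to\infty$ has a subsequence for which there is a measure $\mu$ on $[0,\infty)$, of total mass $m_*/4\pi$, with the following properties. All functions are evaluated at time $\sigma_i+\sigma$.
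\begin{enumerate}
\item $\int\varphi\rho\,dy\to\int\varphi\,d\mu$ for all $\varphi\in C_c([0,\infty))$, locally uniformly in $\sigma$.
\item In the sense of distributions on $\cR\times(0,\infty)$,
$$
p\to0,\qquad w\to\frac{y^2}9\mu,\qquad k\to\frac{y^2}{36}\mu .
$$
\item Every $c>0$ in $\supp\mu$ satisfies $\mu(\{c\})\geq\frac23c^3$. In particular, $\supp\mu$ is bounded and can accumulate only at $0$.
\item $\cK\to\frac1{18}\int y^2d\mu$ in the sense of distributions on $\cR$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $b\in\mathcal B$, the derivative of $\int b\rho$ is $2\int b'p$, which is bounded in $L^2_{loc}(d\sigma)$. So, along a subsequence, $\rho$ converges vaguely on $[0,\infty)$, locally uniformly in $\sigma$. We may also assume that $p,k,w$ converge as measures on $\cR\times(0,\infty)$. We mark the limits with the superscript $\infty$.

By Proposition \ref{P:pressure}, $2k^\infty=\frac12w^\infty$. Lemma \ref{L:lower} then gives $-4\xi p^\infty+2\xi^2\rho^\infty\geq0$ for every $\xi\in\cR$, so $p^\infty=0$. The first law in \eqref{E:local} shows that $\rho^\infty=\mu$ does not depend on $\sigma$. The second gives $w^\infty=\frac{y^2}9\mu$. This proves (1) and (2).

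For (3), let $c$ be interior to $I=[a,a']\subset(0,\infty)$, and let $\theta\in C_c^\infty(I)$ with $\theta(c)\neq0$. By \eqref{E:GN},
\begin{equation}
\label{E:locGN}
\int\theta^2w\leq\frac1{a^2}\Big(\int_I\rho\Big)\Big(\int\theta^2\rho\Big)^{1/2}\Big(\int\theta^2k\Big)^{1/2}+C\ep .
\end{equation}
Average in time and pass to the limit:
$$
\frac19\int\theta^2y^2d\mu\leq\frac{\mu(I)}{6a^2}\Big(\int\theta^2d\mu\Big)^{1/2}\Big(\int\theta^2y^2d\mu\Big)^{1/2}.
$$
Thus $\mu(I)\geq\frac23a^3$. Now shrink $I$ to $c$.

For (4), it suffices by \eqref{E:energy} to show that no part of $w$ is lost at $y=0$ or $y=\infty$. By \eqref{E:GN}, $\int_{y>R}w\leq CR^{-2}\cK^{1/2}$. The identity \eqref{E:origin} also holds for a fixed small $\ell$, and $X_\ell=y$ on $[0,\ell]$. Together with Proposition \ref{P:pressure}, it gives $\limsup\langle\int_0^\ell w\rangle\leq C\ell$ for $\zeta\geq0$.

It remains to find the total mass. By \eqref{E:apriori}, $\int_t^T\|\nabla u\|_{L^2}\,ds\leq C\tau^{1/3}$. So $\int\varphi|u(t)|^2dx$ converges for each $\varphi\in C_c^1(\cR^3)$, and differs from its limit by at most $C\tau^{1/3}\|\nabla\varphi\|_{L^\infty}$. Take $\varphi=\theta_1(|x|/R\tau^{1/3})$ and let $t\to T$ along the sequence. We obtain $|4\pi\int\theta_1(y/R)\,d\mu-m_*|\leq C/R$, and we let $R\to\infty$.
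\end{proof}

Let $\Omega$ be the set of all vague limit points of $\rho(\sigma)$ as $\sigma\to\infty$. It is compact. If $\rho(\sigma_i)\to\mu$, then (1)--(4) hold along the whole sequence.

\section{A higher-order virial identity for the 1D equation}
\label{S:1d}

In this section $x\in\cR$ and a prime denotes $\partial_x$. We fix $M_0>0$ and $\omega>0$, and consider $q\in H^1(\cR)$ with $\|q\|_{L^2}^2\leq M_0$. The parameter $\kappa\geq1$ is large in terms of $M_0$. Implicit constants depend only on $M_0$ and $\omega$.

\subsection{The generating function}
The operators $R_\pm=(1\mp\kappa^{-1}\partial_x)^{-1}$ are convolutions with one-sided exponential probability densities. They are transposes of each other, and $\|R_\pm f\|_{L^\infty}\leq\kappa^{1/2}\|f\|_{L^2}$. By contraction in the ball of radius $\frac12$ in $L^\infty$, the equations
$$
\alpha=-\kappa^{-1}R_-(\bar q+q\alpha^2),\qquad \beta=-\kappa^{-1}R_+(q+\bar q\beta^2)
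$$
have unique solutions. These satisfy the Riccati equations
$$
\alpha'=-\kappa\alpha-\bar q-q\alpha^2,\qquad \beta'=\kappa\beta+q+\bar q\beta^2 .
$$
Put
$$
f=\frac\alpha{1-\alpha\beta},\qquad g=\frac\beta{1-\alpha\beta},\qquad \gamma=2\alpha g,\qquad \Gamma=|q|^2+(q'+\kappa q)\alpha .
$$
Since $(\alpha\beta)'=(q\alpha-\bar q\beta)(1-\alpha\beta)$, we have $f'=-\kappa f-\bar q(1+\gamma)$ and $g'=\kappa g+q(1+\gamma)$. Thus
\begin{equation}
\label{E:fg}
f=-\kappa^{-1}R_-\big[\bar q(1+\gamma)\big],\quad g=-\kappa^{-1}R_+\big[q(1+\gamma)\big],\quad \gamma=2fg-\tfrac12\gamma^2 .
\end{equation}
We also have the pointwise bounds
\begin{equation}
\label{E:ptwise}
|\alpha|+|f|\lesssim\kappa^{-1}R_-|q|\lesssim\kappa^{-1/2},\qquad |\beta|+|g|\lesssim\kappa^{-1}R_+|q|\lesssim\kappa^{-1/2}.
\end{equation}
In particular $\|q\alpha\|_{L^1}\lesssim\kappa^{-1}$. Hence the operator $\mathcal D=\partial_x+\kappa+2q\alpha$ has an inverse on $L^2$ whose kernel is bounded by $2e^{-\kappa|x-x'|}$.

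\begin{lemma}
\label{L:law}
Suppose that $q_\sigma=\frac i\ep(q''+2|q|^2q+Vq)+e$, where $V$ is real. Then
$$
\partial_\sigma(q\alpha)=\frac i\ep\Gamma'+fe+g\bar e-\frac i{2\ep}V'\gamma+(g\dot\alpha)',
$$
where $\dot\alpha=\mathcal D^{-1}\big(\frac i\ep V'\alpha-\bar e-\alpha^2e\big)$.
\end{lemma}

\begin{proof}
Differentiating the Riccati equation gives $\mathcal D\alpha_\sigma=-\bar q_\sigma-\alpha^2q_\sigma$. Let $N=q''+2|q|^2q$ and
$$
Z_0=\bar q'-\kappa\bar q-(\kappa^2+2|q|^2)\alpha-(q'+\kappa q)\alpha^2 .
$$
Substituting for $\alpha'$ and comparing powers of $\alpha$, one finds
$$
\mathcal DZ_0=\bar N-\alpha^2N,\qquad \alpha N+qZ_0=\Gamma',\qquad \mathcal D(V\alpha)=V'\alpha-V(\bar q-\alpha^2q).
$$
Hence $\alpha_\sigma=\frac i\ep(Z_0-V\alpha)+\dot\alpha$, and $\partial_\sigma(q\alpha)=\frac i\ep\Gamma'+\alpha e+q\dot\alpha$. To conclude, use $(g\dot\alpha)'=q\dot\alpha+g\mathcal D\dot\alpha$ and $\alpha+g\alpha^2=f$.
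\end{proof}

\subsection{The sum of squares}
Define
$$
A=\int q\alpha,\qquad \mathcal I=\int\Gamma,\qquad \mathcal T=-\int(fq'-g\bar q'),\qquad \mathcal G=\int\gamma .
$$
With $\fp=\I\bar qq'$, we also write
$$
M=\int|q|^2,\qquad P=\int\fp,\qquad K=\int|q'|^2,\qquad W=\int|q|^4 .
$$
Let $\tilde q=R_+q$, which belongs to $H^2$. A tilde on any other quantity means that it is computed from $\tilde q$. Put
$$
z=\tilde q''+2|\tilde q|^2\tilde q-\omega\tilde q,\qquad \mathcal S=\|z\|_{L^2}^2+4\|\tilde\fp\|_{L^2}^2,
$$
$$
\mathcal N=\|\tilde q''\|_{L^2}^2,\qquad \Lambda=(1+\mathcal N)^{1/4}.
$$
By interpolation, $\|\tilde q'\|_{L^2}\lesssim\Lambda$ and $\|\tilde q\|_{L^\infty}\lesssim\Lambda^{1/2}$. It follows that $\Lambda^4\sim1+\mathcal S$. Also $\mathcal N\leq\kappa^2K$, and
\begin{equation}
\label{E:qtilde}
\|q-\tilde q\|_{H^1}=\kappa^{-1}\|\tilde q'\|_{H^1}\lesssim\Lambda^2/\kappa .
\end{equation}

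\begin{lemma}
\label{L:expand}
Let
$$
\mathcal F=\kappa^4\I A+(\kappa^2+\omega)P,\qquad \mathcal W=-\kappa^4\R\big(2\mathcal I+\tfrac32\mathcal T+\tfrac\omega2\mathcal G\big).
$$
Then, uniformly in $q$ and $\kappa$,
\begin{align}
\label{E:W}
\mathcal W&=\mathcal S+\kappa^2(2W-K-\omega M)+\omega(W+K-\omega M)+O(\Lambda^4/\kappa),\\
\label{E:F}
\mathcal F&=\I\int\bar{\tilde q}'z-\int|\tilde q|^2\tilde\fp+O(\Lambda^4/\kappa),\\
\label{E:H}
\kappa^3\R A+\kappa^2M&=\tilde K-\tilde W+O\big((1+\tilde K)/\kappa\big).
\end{align}
\end{lemma}

\begin{proof}
Put $d_+=R_+q'$ and $d_-=R_-\bar q'$, so that $R_+q=q+d_+/\kappa$ and $R_-\bar q=\bar q-d_-/\kappa$. Let $B=\kappa^{-1}(\bar qd_+-qd_-)$. The equation for $\alpha$, an integration by parts and \eqref{E:fg} give the exact formulas
\begin{equation}
\label{E:exact}
\begin{gathered}
\kappa A=-\int\bar q\tilde q-\int q\tilde q\alpha^2,\qquad \mathcal T=\int B+\int\gamma B,\\
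\mathcal I=2\int\bar q(q-\tilde q)+\int q(q-2\tilde q)\alpha^2 .
\end{gathered}
\end{equation}
The quadratic part of $\mathcal G$ is $2\kappa^{-2}\int R_-\bar q\,R_+q$. By Plancherel's theorem,
\begin{equation}
\label{E:quad}
\begin{gathered}
\kappa^4\R\,2\int\bar q(q-\tilde q)=-\kappa^4\int B=2\kappa^2K-2\mathcal N,\\
\kappa^2\R\int R_-\bar q\,R_+q=\kappa^2M-3K+O(\mathcal N/\kappa^2),\\
\kappa^3\I\int\bar q\tilde q=\kappa^2P-\I\int\bar{\tilde q}'\tilde q'',\qquad \kappa^2\R\int\bar q\tilde q=\kappa^2M-\tilde K .
\end{gathered}
\end{equation}

\emph{Case 1: $\Lambda\leq\kappa$.} Here $\|q'\|_{L^2}\lesssim\Lambda$, and we have
\begin{gather*}
\|q\|_{L^\infty}+\|\kappa\alpha\|_{L^\infty}\lesssim\Lambda^{1/2},\qquad \|\gamma\|_{L^\infty}\lesssim\Lambda/\kappa^2,\qquad \|d_\pm\|_{L^2}\lesssim\Lambda,\\
\|d_\pm\|_{L^\infty}\lesssim\Lambda^{3/2},\qquad \|d_\pm'\|_{L^2}\leq\Lambda^2,\qquad d_+=q'+d_+'/\kappa,\qquad d_-=\bar q'-d_-'/\kappa .
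\end{gather*}
Set
$$
Y=-\R\int(|q|^2\bar q)'q',\qquad Z=\int|q|^6,\qquad U=\int\fp^2 .
$$
From $\bar qq'=\frac12(|q|^2)'+i\fp$ we get $\R\int(q^2\bar q'^{\,2}-4|q|^2|q'|^2)=Y-4U$.

In the next three formulas the errors are measured in $L^2$:
\begin{align*}
B&=2i\kappa^{-1}\fp+\kappa^{-2}(\bar qd_+'+qd_-')=2i\kappa^{-1}\fp+O(\Lambda^{5/2}/\kappa^2),\\
\kappa^2\gamma&=2R_-\bar q\,R_+q+O(\Lambda^{3/2}/\kappa^2)=2|q|^2+2B+O(\Lambda^{5/2}/\kappa^2),\\
-\kappa\alpha&=R_-\bar q+\kappa^{-2}|q|^2\bar q+O(\Lambda^2/\kappa^3).
\end{align*}
Integrating the terms $d_\pm'$ by parts, and using $\|(|q|^2q)'\|_{L^2}\lesssim\Lambda^2$, we obtain
$$
\kappa^2\R\int|q|^2B=2Y+O(\Lambda^4/\kappa),\qquad \kappa^2\int B^2=-4U+O(\Lambda^4/\kappa).
$$
Therefore
\begin{equation}
\label{E:Texp}
\kappa^4\R\mathcal T=-2\kappa^2K+2\mathcal N+4Y-8U+O(\Lambda^4/\kappa).
\end{equation}
Next, $q-2\tilde q=-(q+2d_+/\kappa)$, and so
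\begin{align*}
\kappa^2\int q(q-2\tilde q)\alpha^2
&=-\int q\Big(q+\frac{2d_+}\kappa\Big)\Big(\bar q-\frac{d_-}\kappa\Big)^2-\frac{2Z}{\kappa^2}+O\Big(\frac{\Lambda^3}{\kappa^3}\Big)\\
&=-W-2\int|q|^2B-\frac1{\kappa^2}\int\big(q^2\bar q'^{\,2}-4|q|^2|q'|^2\big)-\frac{2Z}{\kappa^2}+O\Big(\frac{\Lambda^4}{\kappa^3}\Big).
\end{align*}
This yields
\begin{equation}
\label{E:Iexp}
\kappa^4\R\mathcal I=\kappa^2(2K-W)-(2\mathcal N+5Y-4U+2Z)+O(\Lambda^4/\kappa).
\end{equation}
By \eqref{E:fg}, the nonquadratic part of $2\kappa^4\int fg$ is $8W+O(\Lambda^2/\kappa)$, while $\frac12\kappa^4\int\gamma^2=2W+O(\Lambda^2/\kappa)$. Thus
\begin{equation}
\label{E:Gexp}
\kappa^4\R\mathcal G=2\kappa^2M+6(W-K)+O(\Lambda^4/\kappa).
\end{equation}
Combining \eqref{E:Texp}--\eqref{E:Gexp}, we find
$$
\mathcal W=\kappa^2(2W-K-\omega M)+\mathcal N+4Y+4Z+4U-3\omega(W-K)+O(\Lambda^4/\kappa).
$$
On the other hand, expanding the square gives
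$$
\mathcal S=\mathcal N+4\tilde Y+4\tilde Z+4\tilde U-2\omega(2\tilde W-\tilde K)+\omega^2\tilde M .
$$
The norms of $q-\tilde q$ in $L^2$, $L^\infty$ and $\dot H^1$ are $O(\Lambda/\kappa)$, $O(\Lambda^{3/2}/\kappa)$ and $O(\Lambda^2/\kappa)$. So the tildes can be removed at a cost $O(\Lambda^4/\kappa)$, and \eqref{E:W} follows.

In the same way, $\kappa^3\I\int q\tilde q\alpha^2=3\int|q|^2\fp+O(\Lambda^3/\kappa)$. Hence
$$
\mathcal F=\I\int\bar{\tilde q}'\tilde q''-3\int|\tilde q|^2\tilde\fp+\omega\tilde P+O(\Lambda^4/\kappa),
$$
which is \eqref{E:F}.

\emph{Case 2: $\Lambda\geq\kappa$.} By \eqref{E:quad}, the quadratic parts of the two sides of \eqref{E:W} and \eqref{E:F} still agree up to $O(\Lambda^4/\kappa)$. It remains to see that every other term is $O(\Lambda^4/\kappa)$. By \eqref{E:fg}, \eqref{E:ptwise} and \eqref{E:exact}, the nonquadratic parts of $\mathcal W$ and $\mathcal F$ are $O(\kappa^3)$. The nonquadratic parts of $\mathcal S$ and of the right side of \eqref{E:F} are $O(\Lambda^3)$. Finally, $\kappa^2W\lesssim\kappa^2K^{1/2}\lesssim\kappa^2\Lambda+\kappa\Lambda^2$.

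\emph{Proof of \eqref{E:H}.} Let $\Lambda_1=1+\tilde K^{1/2}$. Then $\|\tilde q\|_{L^\infty}+\|\kappa\alpha\|_{L^\infty}\lesssim\Lambda_1^{1/2}$, and $\|q-\tilde q\|_{L^2}+\|\kappa\alpha+\bar q\|_{L^2}\lesssim\Lambda_1/\kappa$. So $\kappa^2\int q\tilde q\alpha^2=\tilde W+O(\Lambda_1^2/\kappa)$. Now use \eqref{E:exact} and \eqref{E:quad}.
\end{proof}

\section{Asymptotic profile}
\label{S:profile}

Suppose that $\rho(\sigma_i)\to\mu\in\Omega$, and let $c>0$ be a point of $\supp\mu$. Set
$$
\omega=\frac{c^2}{12},\qquad Q(x)=\sqrt\omega\,\sech(\sqrt\omega\,x),
$$
so that $Q''+2Q^3=\omega Q$ and $\|Q\|_{L^2}^2=c/\sqrt3$. Choose $\chi\in C_c^\infty((0,\infty))$, $0\leq\chi\leq1$, equal to $1$ near $c$, whose support meets $\supp\mu$ only at $c$. We magnify the solution near this sphere by setting
\begin{equation}
\label{E:qdef}
q(\sigma,x)=\sqrt{\frac\ep2}\;\chi(y)\,e^{i(y-c)^2/12\ep}\,\frac{\psi(\sigma,y)}y,\qquad y=c+\ep x .
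\end{equation}
Let $\mathcal Q_{n,D}$ be the set of sums $\sum_{l=1}^ne^{i\vartheta_l}Q(\cdot-x_l)$ with $|\ep x_l|\leq1/D$ and $|x_l-x_{l'}|\geq D$ for $l\neq l'$.

\begin{proposition}
\label{P:profile}
There is an integer $n\geq1$ such that $\mu(\{c\})=\frac2{\sqrt3}nc^3$ and, for every $D$,
\begin{equation}
\label{E:profile}
\int_{\sigma_i}^{\sigma_i+1}\dist_{H^1}\big(q(\sigma),\mathcal Q_{n,D}\big)^2\,d\sigma\to0 .
\end{equation}
Moreover, $\liminf\|q(\sigma_i)\|_{L^4}>0$. If $n=1$, then $\dist_{L^2}(q(\sigma_i),\mathcal Q_{1,D})\to0$.
\end{proposition}

\begin{proof}
We evaluate all quantities at time $\sigma_i+\sigma$, and use the notation of \S\ref{S:1d}. The norm $\|q\|_{L^2}$ is bounded, and $K\leq C(1+\cK)$.

\emph{Step 1. The low-order quantities.} By Proposition \ref{P:limit}, locally uniformly in $\sigma$,
\begin{equation}
\label{E:massconc}
M\to M_c:=\frac{\mu(\{c\})}{2c^2},\qquad \|q\|_{L^2(|\ep x|\geq\delta)}\to0\quad\text{for each }\delta>0 .
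\end{equation}
We also have
\begin{gather*}
P=\frac12\int\frac{\chi^2}{y^2}\Big(p+\frac{y-c}6\rho\Big)dy,\qquad W=\frac14\int\frac{\chi^4}{y^2}\,w\,dy,\\
K=\frac12\int\frac{\chi^2}{y^2}\,k^{(c-y)/6}\,dy+O(\ep(1+\cK)).
\end{gather*}
So, in the sense of distributions in $\sigma$, we get $P\to0$, $K\to\frac13\omega M_c$ and $W\to\frac23\omega M_c$. In particular,
\begin{equation}
\label{E:loworder}
P\to0,\qquad 2W-K-\omega M\to0,\qquad W+K-\omega M\to0 .
\end{equation}

\emph{Step 2. The drift of $A$.} Let $V(y)$ be a real test function equal to $y^2/18$ on $\supp\chi$. A computation from \eqref{E:psi} gives
$$
q_\sigma=\frac i\ep\big(q''+2|q|^2q+V(y)q\big)+e_1+e_2,\qquad e_1=\frac{2i}yq'+\frac{y-c}{3y}q .
$$
The quadratic phase in \eqref{E:qdef} was chosen to cancel the dilation term $-\frac13(xq'+\frac12q)$. The cutoff error $e_2$ vanishes where $\chi$ is locally equal to $1$, and $\|e_2\|_{L^2}\leq C\ep^{-1}(1+\cK)^{1/2}$.

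Choose a real test function $a(y)$, supported in the interior of $\{\chi=1\}$, with
$$
a(c)=1,\qquad a_y(c)=\frac8{3c}.
$$
Fix a large $\kappa$ and let $A_a=\int a(y)\,q\alpha\,dx$. By Lemma \ref{L:law},
\begin{align*}
\frac{dA_a}{d\sigma}={}&-i\int a_y\Gamma\,dx+\int a\Big(fe_1+g\bar e_1-\frac i2V_y\gamma\Big)dx\\
&-\frac13\int(y-c)a_y\,q\alpha\,dx-\ep\int a_y\,g\dot\alpha\,dx .
\end{align*}
In the variable $x$, the supports of $a$ and $e_2$ are at distance $\gtrsim1/\ep$. Since the kernel of $\mathcal D^{-1}$ decays exponentially, $\|\dot\alpha\|_{L^2(\supp a)}\leq C_\kappa(1+\cK)^{1/2}$. So the last integral tends to $0$ in $L^1_{loc}(d\sigma)$, and
\begin{equation}
\label{E:equicont}
|dA_a/d\sigma|\leq C_\kappa(1+\cK)^{1/2}.
\end{equation}
By \eqref{E:ptwise}, the functions $\alpha,f,g$ share the concentration property \eqref{E:massconc} of $q$. Each of the remaining terms is a product of a bounded continuous function of $y$, one of $q,\alpha,f,g$, and a factor that is $O_\kappa((1+\cK)^{1/2})$ in $L^2$. We may therefore replace the functions of $y$ by their values at $c$. We find that $A_a-A\to0$ locally uniformly, and
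$$
\frac{dA_a}{d\sigma}+i\Big(\frac8{3c}\mathcal I+\frac2c\mathcal T+\frac c{18}\mathcal G\Big)\to0\quad\text{in }L^1_{loc}(d\sigma).
$$
Take the imaginary part and use $P\to0$. The result is
\begin{equation}
\label{E:drift}
\frac{3c}4\frac{d\mathcal F}{d\sigma}-\mathcal W\to0\quad\text{in the sense of distributions.}
\end{equation}

\emph{Step 3. The sum of squares is small.} In this step $C$ does not depend on $\kappa$. By \eqref{E:F} and $\Lambda^4\sim1+\mathcal S$, for every $0<\delta\leq1$,
$$
|\mathcal F|\leq C(1+\mathcal S)^{1/4}\mathcal S^{1/2}+\frac C\kappa(1+\mathcal S)\leq\delta+\frac C\kappa+\frac C\delta\mathcal S .
$$
Since $\mathcal S\leq C_\kappa(1+\cK)$, along a subsequence $\mathcal S\,d\sigma$ and $\mathcal F\,d\sigma$ converge to measures $\nu$ and $F$ on $\cR$. These have uniformly bounded mass on unit intervals. By \eqref{E:W}, \eqref{E:loworder} and \eqref{E:drift}, for large $\kappa$,
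$$
\frac{3c}4F'\geq\frac12\nu-\frac C\kappa\,d\sigma,\qquad |F|\leq\Big(\delta+\frac C\kappa\Big)d\sigma+\frac C\delta\nu .
$$
Test the first inequality against $\phi=e^{-|\sigma|/L}$, for which $|\phi'|\leq\phi/L$. This gives
$$
\int\phi\,d\nu\leq C\delta+\frac{CL}\kappa+\frac C{\delta L}\int\phi\,d\nu .
$$
Choose $L=\kappa^{1/2}$ and $\delta=\kappa^{-1/4}$, and absorb the last term. Since this applies to every subsequence,
\begin{equation}
\label{E:Ssmall}
\limsup_{i\to\infty}\int_{\sigma_i}^{\sigma_i+1}\mathcal S\,d\sigma\leq C\kappa^{-1/4}.
\end{equation}

\emph{Step 4. Decomposition into solitons.} We recall a standard fact. Suppose that $v_l\in H^2(\cR)$ is bounded in $L^2$ and $v_l''+2|v_l|^2v_l-\omega v_l\to0$ in $L^2$. Then, along a subsequence, $v_l$ is within $o(1)$ in $H^1$ of a finite sum of translates and phase rotations of $Q$ whose mutual distances tend to infinity. Indeed, $v_l$ is bounded in $H^2$. If $\|v_l\|_{L^\infty}\to0$, then pairing the equation with $v_l$ shows that $v_l\to0$ in $H^1$. Otherwise a sequence of translates converges locally uniformly to a nonzero $H^2$ solution, which must be $e^{i\vartheta}Q(\cdot-x_0)$. After subtracting it, the hypotheses still hold and the mass has dropped by $\|Q\|_{L^2}^2+o(1)$. So the process terminates.

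Thus, given $\delta>0$, there is $\delta'>0$ independent of $\kappa$ with the following property. Whenever $\mathcal S\leq\delta'$, the function $\tilde q$ is within $\delta$ in $H^1$ of a sum of solitons at mutual distances at least $1/\delta$. By \eqref{E:qtilde}, $q$ is within $\delta+C/\kappa$ of the same sum. By \eqref{E:Ssmall}, the set of times where $\mathcal S>\delta'$ has measure at most $C\kappa^{-1/4}/\delta'+o(1)$. The integral of $\|q\|_{H^1}^2\leq C(1+\mathcal S)$ over that set obeys a bound of the same form.

We let $i\to\infty$, then $\kappa\to\infty$, then $\delta\to0$. The first part of \eqref{E:massconc} shows that $M_c=n\|Q\|_{L^2}^2$ for an integer $n\geq1$, and that the sums have exactly $n$ terms. The second part shows that $\ep x_l\to0$. This proves \eqref{E:profile} and the formula for $\mu(\{c\})$.

\emph{Step 5. Fixed times.} By \eqref{E:profile} there are $\sigma_i'=\sigma_i+o(1)$ at which $q$ is within $o(1)$ in $H^1$ of a sum of $n$ solitons with diverging distances. By \eqref{E:equicont} and \eqref{E:apriori}, for each $\kappa$ the values of $A$ at $\sigma_i$ and $\sigma_i'$ differ by $o(1)$, and the same is true of $M$. Apply \eqref{E:H} at both times. Since $\tilde W\lesssim\tilde K^{1/2}$, we see that at time $\sigma_i$ the quantity $\tilde K$ is bounded independently of $\kappa$ for large $i$, and that
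$$
\limsup_{i\to\infty}|\tilde K-\tilde W-nE_Q|\leq C/\kappa,\qquad E_Q=\|Q'\|_{L^2}^2-\|Q\|_{L^4}^4<0 .
$$
So $W\geq\tilde W\geq|E_Q|/2$ for large $\kappa$ and $i$. Also $\|q-\tilde q\|_{L^2}\leq C/\kappa$. If $n=1$, then $\tilde q$ has nearly the mass and energy of $Q$. By Cazenave-Lions \cite{CL}, every sequence with $M\to\|Q\|_{L^2}^2$ and $K-W\to E_Q$ converges to $Q$ in $H^1$ up to phases and translations. Letting $\kappa\to\infty$ gives the last claim.
\end{proof}

\section{Convergence of the parameters}
\label{S:conv}

By Propositions \ref{P:limit} and \ref{P:profile}, every $\mu\in\Omega$ has the form
\begin{equation}
\label{E:muform}
\mu=\mu(\{0\})\,\delta_0+\frac2{\sqrt3}\sum_{j\geq1}c_j(\mu)^3\,\delta_{c_j(\mu)},\qquad c_1(\mu)\geq c_2(\mu)\geq\dots\geq0,
\end{equation}
where each sphere is repeated according to its multiplicity $n$. The total mass is $m_*/4\pi$, so the sequence $(c_j(\mu))$ determines $\mu$. Since $c_j\leq Cj^{-1/3}$, each $c_j$ is a continuous function on $\Omega$. We will show that $\Omega$ is a single point, and then deduce Theorem \ref{T:main}. The tool is that mass cannot drift inward through an empty region.

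\begin{lemma}
\label{L:mono}
Let $I=[a,a']\subset(0,\infty)$, let $\theta\in C_c^\infty(I)$ with $\int\theta^2=1$, and put $\phi=\int_0^y\theta^2$. There is $\eta>0$ such that, if $\int_I\rho\leq\eta$ for all times in $[\sigma_1-1,\sigma_2+1]$, then
$$
\int(1-\phi)\rho(\sigma_2)\,dy\leq\int(1-\phi)\rho(\sigma_1)\,dy+o(1)
$$
as $\sigma_1\to\infty$, uniformly in $\sigma_2\geq\sigma_1$.
\end{lemma}

\begin{proof}
By \eqref{E:local},
$$
\frac d{d\sigma}\Big[\int\theta^2p-\frac16\int(1-\phi)\rho\Big]=\int(\theta^2)'\Pi+\int\theta^2\Big(\frac y9\rho-\frac wy\Big)+O(\ep^2).
$$
Use \eqref{E:locGN} and $k=\frac12\Pi+\frac14w$. For small $\eta$ we obtain
$$
\int\theta^2w\leq C_\eta\int\theta^2\big(\rho+\tfrac12\Pi\big)+C\ep,
$$
with a constant $0<C_\eta\leq a^2/9$. So the derivative above is at least $\int b\,\Pi-C\ep$, where $b=(\theta^2)'-C_\eta\theta^2/2a\in\mathcal B$.

Average with a function $\zeta\geq0$ of integral one supported in $[-1,1]$, and integrate from $\sigma_1$ to $\sigma_2$. The right side is $o(1)$ by Proposition \ref{P:pressure}. At the endpoints, Proposition \ref{P:limit} shows that $\langle\int\theta^2p\rangle=o(1)$ and that $\int(1-\phi)\rho$ differs from its average by $o(1)$.
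\end{proof}

\begin{proposition}
\label{P:unique}
The set $\Omega$ consists of one measure.
\end{proposition}

\begin{proof}
Suppose that $c_1,\dots,c_{j-1}$ are constant on $\Omega$, where $j\geq1$. We show that $c_j$ is constant too. Let $\bar c=\max_\Omega c_j$, which we may assume is positive. Let $l\geq j$ be the largest index for which $c_l(\mu^*)=\bar c$ for some $\mu^*\in\Omega$. Then $\max_\Omega c_{l+1}<\bar c$. Choose $I=[a,a']$ strictly between these two numbers, and take $\phi,\eta$ as in Lemma \ref{L:mono}.

For every $\mu\in\Omega$,
\begin{equation}
\label{E:outer}
\int\phi\,d\mu\leq\frac2{\sqrt3}\sum_{h\leq l}c_h(\mu)^3\leq\int\phi\,d\mu^* .
\end{equation}
Let $0<\delta<\frac2{\sqrt3}(\bar c^3-a'^3)$. If $\int\phi\,d\mu\geq\int\phi\,d\mu^*-\delta$, then \eqref{E:outer} forces $c_l(\mu)>a'$, and so $\mu(I)=0$.

Write $\mathsf I(\sigma)=\int(1-\phi)\rho(\sigma)$ and $\mathsf I^*=\int(1-\phi)\,d\mu^*$, and recall that all measures in $\Omega$ have the same mass. By Proposition \ref{P:limit} and a compactness argument, if $\sigma$ is large and $\mathsf I(\sigma)\leq\mathsf I^*+\delta$, then $\int_I\rho\leq\eta$ on $[\sigma-1,\sigma+1]$.

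Take $\sigma_i\to\infty$ with $\rho(\sigma_i)\to\mu^*$. By Lemma \ref{L:mono} and continuity, $\mathsf I(\sigma)\leq\mathsf I^*+o(1)$ as $i\to\infty$, uniformly in $\sigma\geq\sigma_i$. Therefore $\int\phi\,d\mu\geq\int\phi\,d\mu^*$ for all $\mu\in\Omega$. By \eqref{E:outer}, $c_j(\mu)=\bar c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} and Corollary \ref{C:rate}]
Let $\Omega=\{\mu\}$. Let $J$ be the number of positive $c_j$ in \eqref{E:muform}, and put $m_j=8\pi c_j^3/\sqrt3$ and $m_0=4\pi\mu(\{0\})$. Then $c_j=c(m_j)$, and part 1 is the statement that $\rho(\sigma)\to\mu$. Propositions \ref{P:limit} and \ref{P:profile} now hold along every sequence $\sigma_i\to\infty$.

By \eqref{E:energy},
$$
\tau^{-2/3}\int_t^T(T-s)\|\nabla u\|_{L^2}^2\,ds=4\pi\int_0^\infty e^{-2\sigma'/3}\,\cK(\sigma+\sigma')\,d\sigma' .
$$
By \eqref{E:apriori} and Proposition \ref{P:limit}(4), this tends to $\frac1{12}\sum m_jc_j^2$. This proves the corollary.

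For part 2, we undo \eqref{E:qdef}. Where $\chi=1$ we have
$$
q=2^{-1/2}\ep^2e^{i(y^2+(y-c)^2)/12\ep}\,u,\qquad r=\ep c+\ep^2x .
$$
If $c=c(m)$ and $r_0=\ep c+\ep^2x_0$, this transformation takes $S_m(t;r_0,\vartheta)$ to
$$
e^{i\vartheta'}\exp\Big(\frac{i\ep x_0}3(x-x_0)+\frac{i\ep}6(x-x_0)^2\Big)Q(x-x_0)
$$
for some phase $\vartheta'$. This is within $O(|\ep x_0|+\ep)$ of $e^{i\vartheta'}Q(\cdot-x_0)$ in $H^1$. On the shell $\supp\chi$, the norm $\tau^{2/3}\|\nabla\cdot\|_{L^2(\cR^3)}$ of a radial function is controlled by the $H^1(dx)$ norm of its transform, and the $L^2$ norms are equivalent.

Let $N\leq J$ be finite, with $N=J$ or $m_{N+1}<m_N$. Let $\mathcal M_{N,D}(t)$ be the set of sums $\sum_{j\leq N}S_{m_j}(t;r_j,\vartheta_j)$ with $|r_j\tau^{-1/3}-c_j|\leq1/D$ and $|r_j-r_l|\geq D\tau^{2/3}$ for $j\neq l$. We apply \eqref{E:profile} in a small neighborhood of each of the distinct values among $c_1,\dots,c_N$. Outside these neighborhoods the sums are exponentially small. There, by Proposition \ref{P:limit}(2) and (4), the time average of $\tau^{4/3}\int|\nabla u|^2dx$ is asymptotically at most $\frac1{18}\sum_{j>N}m_jc_j^2$. Hence, for every large $D$,
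$$
\limsup_{\sigma\to\infty}\int_\sigma^{\sigma+1}\tau^{4/3}\dist_{\dot H^1}\big(u,\mathcal M_{N,D}\big)^2\,d\sigma'\leq\frac1{18}\sum_{j>N}m_jc_j^2 ,
$$
where the integrand is evaluated at time $\sigma'$. The right side tends to $0$ as $N\to J$. Choose step functions $N=J(t)\to J$ and $D(t)\to\infty$ that increase slowly enough, and choose a nearest point of the compact set $\mathcal M_{N,D}(t)$ measurably in $t$. Then the averages of $\tau^{4/3}\|\nabla\tilde u\|_{L^2}^2$ over unit intervals of $\sigma$ tend to $0$. This gives \eqref{E:resolution}.

Finally, part 3 follows from the last two claims of Proposition \ref{P:profile}, since $\|q\|_{L^4}^4\leq C\int w=2C\cK+o(1)$.
\end{proof}

\section{Further questions}
\label{S:general}

Theorem \ref{T:main} says which configurations are possible at the order $(T-t)^{-2/3}$. It does not say which families $(m_j)$ occur. In particular, we do not construct the solutions with several spheres proposed in \cite{HR}, and we do not decide whether $J$ can be infinite. The mass $m_0$ accounts for any collapse on a scale smaller than $(T-t)^{1/3}$, such as the quasi-classical regime described formally in \cite{ZK}.

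Contracting spheres also exist for the equation $i\partial_tu+\Delta u+|u|^{p-1}u=0$ on $\cR^N$, when $N\geq2$, $p<5$ and the problem is mass supercritical and energy subcritical \cite{MRS}. The arguments of \S\S\ref{S:virial}--\ref{S:conc} rely only on the local conservation laws, but \S\ref{S:1d} needs the cubic power. It would be interesting to know whether the spheres remain universal when the one-dimensional equation is not integrable.

\end{document}
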